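# DIFFUSION AND OHM'S LAW FOR COUPLED PARAXIAL WAVES IN ROUGH RANDOM MEDIA AT ARBITRARY DISORDER

Claude

*Autonomous unpublished manuscript*

In this paper right- and left-going paraxial waves are coupled, to all orders in the backscattering, by a stack of independent thin random screens. Transversely uniform screens would localize the waves. We show that a transversely rough component in the phase of the screens, however small, removes localization at every strength of the disorder. The spectrum is purely absolutely continuous, the mean energy diffuses in depth with the coefficient given by ray theory, and the mean transmittance of $L$ screens is at least of order $1/L$. In three dimensions this holds when the Hurst exponent of the phase is below $1/2$. When it is below $2/5$, the transmittance is asymptotic to a constant times $1/L$. The medium is fixed and no scaling limit is taken.

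**1. Introduction.** Paraxial models of waves in random media are tractable because a one-way wave meets each slice of the medium only once. Garnier and Sølna [6] treated a wave that crosses a three-dimensional random slab twice, by reflection at an interface, in a regime in which the random coupling of right- and left-going modes averages out. In [5] they kept this coupling and described the reflected wave for weak backscattering. Much has since been learned about the one-way model; see, for instance, [1]. When backscattering is kept to all orders, the wave meets each slice an unbounded number of times and the moment equations do not close. The first question is then how much power crosses a thick slab.

There are two classical answers. Adding intensities along rays gives diffusion and a transmittance of order $1/L$. This is Ohm's law, found by Stokes for a pile of plates [15]. For waves in randomly layered media it is false: they are localized, and the transmittance decays exponentially [2, 4]. Experiments on stacks with transverse disorder show a crossover from the second behavior toward the first [16].

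For static random Schrödinger operators, diffusion was derived in weak-coupling limits in [3, 7]. Diffusion at fixed coupling is known for potentials that are Markovian in time [8]. Recent preprints report an interval of absolutely continuous spectrum [11] and diffusion [12] for the three-dimensional Anderson model at sufficiently weak disorder. We know of no result on the thick-slab limit of a two-way paraxial model in a fixed three-dimensional medium.

We answer the question for the thin-screen form of the coupled paraxial equations with a rough phase. The results hold at every disorder strength and on the whole spectrum, and they give the diffusion coefficient exactly. The mechanism is that the transverse wavevector escapes to infinity. The wave keeps returning to each screen, but eventually only to parts of it that it has not met. We make this precise in the Wiener chaos expansion, where the order of the scattering events can be reconstructed from their locations, so that no sum over permutations has to be estimated.

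Stopping an expansion at the first recollision and bounding the rest by unitarity is an idea from the weak-coupling literature [3], with a classical counterpart in [9]. Geometric constraints on phase-space paths are used in [7], and the summation of errors is Cook's method [13].

The roughness hypothesis is essential to our proof. It covers planar sections of a Kolmogorov medium, but neither smooth screens nor the $5/3$ law of a thick turbulent layer. The proof also uses the unbounded transverse wavenumbers of the paraxial model, and we claim nothing for the Helmholtz equation.

**2. The wave model and the ray model.** We consider waves in $1+d$ dimensions, with coordinates $(z,x)\in\mathbb R\times\mathbb R^d$ and with screens at $z=n\in\mathbb Z$. Between adjacent screens a wave propagates by the Fresnel operator $F=e^{i\Delta_x/2}$. Let $\psi(n,\sigma,x)$ be the amplitude that arrives at screen $n$ in the direction $\sigma=\pm1$. Scattering followed by propagation defines a unitary operator on $\mathcal H=L^2(\mathbb Z\times\{\pm\}\times\mathbb R^d)$:

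$$(2.1)\qquad (U\psi)(n+\sigma',\sigma',\cdot)=F\sum_\sigma M_n^{\sigma'\sigma}\psi(n,\sigma,\cdot),\qquad M_n=e^{iB_n}\begin{pmatrix}\tau(W_n)&-\overline{\varrho(W_n)}\\ \varrho(W_n)&\tau(W_n)\end{pmatrix}.$$

Rows and columns are ordered $+,-$. The real field $B_n(x)$ describes forward scattering and the complex field $W_n(x)$ describes backscattering. We make three assumptions.

(1) The functions $\tau,\varrho$ are smooth on $\mathbb C=\mathbb R^2$, with derivatives of polynomial growth. Moreover $\tau$ is real and radial, $\varrho(e^{i\theta}w)=e^{i\theta}\varrho(w)$, and $\tau^2+|\varrho|^2=1$. Splitting the mode coupling equations (2.12)–(2.13) of [6] into diffraction, phase and coupling steps gives the example $\tau=1/\cosh|w|$, $\varrho=iw\tanh|w|/|w|$.

(2) The fields $B_n$, $\operatorname{Re}W_n$, $\operatorname{Im}W_n$, $n\in\mathbb Z$, are independent, centered, stationary and Gaussian, with covariances

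$$\int\chi(x+u)\chi(u)\,du\ \int e^{i\xi\cdot x}\nu(d\xi).$$

Here $\nu=\nu_B$ for the first field and $\nu=\nu_W$ for the other two, and these measures are finite and symmetric. The function $\chi$ is real, smooth and supported in the unit ball, with $\int\chi^2=1$. It makes the range of dependence finite. The mean reflectance $p=\mathbb E|\varrho(W_n(x))|^2$ lies in $(0,1)$.

(3) For some $c_0,K_0>0$ and $0<\alpha<d/2$,

$$(2.2)\qquad \nu_B\ge\nu_1:=c_0|\xi|^{-d-\alpha}\mathbf 1_{|\xi|>K_0}\,d\xi .$$

The spectrum $\nu_1$ corresponds, for $d=2$, to the Hurst exponent $\alpha/2$. The Kolmogorov value is $\alpha=2/3$. No parameter is required to be small or large.

The medium occupies $I=\mathbb Z$ or the slab $I=\{1,\dots,L\}$. We set $U_I=U\mathbf 1_I$ and $\psi_t=U_I^t\phi$, with $\phi$ deterministic and of norm one. For the slab, $\phi\in L^2(\mathbb R^d)$ is a beam placed at $(1,+)$, and the wave leaves through the *exits* $(0,-)$ and $(L+1,+)$.

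For a time-harmonic source the transmitted field is the multiple reflection series $\sum_te^{i\theta t}\psi_t(L+1,+)$, where $\theta$ is the phase gained between two screens. The substitution $W_n\to e^{2in\vartheta}W_n$ preserves the law of the medium and multiplies the term of index $t$ by $e^{i\vartheta(t-L)}$. The terms are therefore orthogonal in mean square, and the mean transmittance is, for every $\theta$,

$$(2.3)\qquad q_L(\phi)=\sum_t\mathbb E\|\psi_t(L+1,+)\|^2 .$$

Let $\mu_t$ be the probability measure that gives the mass $\mathbb E\|\psi_t(n,\sigma)\|^2$ to $(n,\sigma)\in I\times\{\pm\}$, and gives to each exit the mean energy that has reached it by time $t$. We set

$$S(t)=\mu_t(I\times\{\pm\}),\qquad A(T)=\sum_{t<T}S(t).$$

The *ray model* is the Markov chain that reverses $\sigma$ with probability $p$ and then moves one step in the new direction. The exits are absorbing, and we denote the transition kernel by $\Pi$. Define

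$$(2.4)\qquad D=\frac{1-p}{p},\qquad h(n,-)=n,\qquad h(n,+)=n-1+D .$$

Along the chain $h$ is a martingale with bounded increments, whose conditional variance is $D$ until absorption. The ray transmittance is therefore $D/(L+D)$, which is Stokes' formula.

**3. The asymptotic Markov property.**

3.1. *Statement of the main results.* We set $\beta_*=d/(2\alpha)-1>0$.

PROPOSITION 3.1. *Under assumptions (1)–(3) the following statements hold.*

(a) *Almost surely the spectrum of $U$ is purely absolutely continuous.*

(b) *For $I=\mathbb Z$ and every $\phi$, the law of $n/\sqrt t$ under $\mu_t$ converges to the centered Gaussian law with variance $D$.*

(c) *For every beam $\phi$, $\liminf_{L\to\infty}Lq_L(\phi)>0$.*

(d) *If $\alpha<2d/5$, then for every beam there is $\ell(\phi)\in(0,\infty)$ such that, for all $\gamma<\beta_*-1/4$,*

$$(3.1)\qquad |(L+D)q_L(\phi)-\ell(\phi)|\le C_\gamma L^{-\gamma}.$$

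*The constant does not depend on $\phi$, and $\ell(e^{i\kappa\cdot x}\phi)\to D$ as $|\kappa|\to\infty$.*

At strong disorder the ray model need not describe the beginning of the evolution. The key estimate says that it describes everything that happens after a large time. We use the Hellinger distance, $\mathsf d(\mu,\mu')^2=\sum(\sqrt\mu-\sqrt{\mu'})^2$.

PROPOSITION 3.2. *For $0<\beta<\beta_*$ there is $C$, independent of $I$ and $\phi$, such that*

$$(3.2)\qquad \mathsf d(\mu_t,\mu_T\Pi^{t-T})^2\le CT^{-2\beta}\,\frac{A(T)}T\qquad\text{for all }t\ge T\ge1 .$$

The proof has three parts.

(1) We follow the wave exactly until its first scattering by a very large wavevector. About this phase we only use unitarity.

(2) From then on we keep only the scattering histories that avoid their own past, and show that they do not interfere.

(3) We show that the discarded amplitudes are summable in time. This is where $\alpha<d/2$ is needed.

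Proposition 3.1 is deduced in Sections 4 and 5.

3.2. *Proof of Proposition 3.2.* In this subsection $\|\cdot\|$ is the $L^2$-norm in all variables, including the medium. We fix a small $\delta\in(0,1/2)$ and a large integer $t_0$. Constants do not depend on $t_0$.

*Step 1. Chaos expansion.* A *mark* is a point $(n,u,\xi,\iota)$ of $X=\mathbb Z\times\mathbb R^d\times\mathbb R^d\times\{0,1,2,3\}$. It has a screen, a position, a wavevector and a type. We equip $X$ with the measure $dn\,du\,\nu_\iota(d\xi)$, where $\nu_0=\nu_B-\nu_1$ and $\nu_2=\nu_3=\nu_W$.

Consider the isonormal Gaussian process on the real space of functions in $L^2(X)$ that are conjugated by $\xi\to-\xi$. Let $G_n^\iota(x)$ be its value on the function equal to $\chi(x-u)e^{i\xi\cdot x}$ on the marks of screen $n$ and type $\iota$, and to zero elsewhere. We may take $B_n=G^0_n+G^1_n$ and $W_n=G_n^2+iG_n^3$.

The chaos expansion is an isometry $Y\mapsto Y[\cdot]$ from $L^2(\Omega)$ onto $L^2(\lambda)$. Here $\lambda$ is the measure on finite subsets of $X$ that equals, on sets of $k$ points, the product measure divided by $k!$. We use two standard properties [10]. First,

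$$(3.3)\qquad \int\sum_{b\subset c}g(b,c\setminus b)\,\lambda(dc)=\iint g(b,b')\,\lambda(db)\lambda(db').$$

Second, let $X'\subset X$ be symmetric in $\xi$. Then $L^2(\lambda)$ is the tensor product of the spaces built on $X'$ and on its complement, and multiplication by a bounded function $Y$ of the noise in $X'$ acts on the first factor. In particular, $(YY')[c]=Y[c\cap X']\,Y'[c\setminus X']$ if the kernel of $Y'$ involves no mark of $X'$.

For a set $b$ of marks on screen $n$, the Hermite expansion gives

$$(3.4)\qquad M_n^{\sigma'\sigma}(x)[b]=m^{\sigma'\sigma}(b)\,k_b(x),\qquad k_b(x)=\prod_{(u,\xi)\in b}\chi(x-u)e^{i\xi\cdot x}.$$

The coefficient $m^{\sigma'\sigma}(b)$ is the mean of the derivative of $M^{\sigma'\sigma}$ taken once in $G^\iota$ for each mark of type $\iota$. Since $\tau$ is even and $\varrho$ is odd, it vanishes unless $\sigma'=\epsilon(b)\sigma$, where $\epsilon(b)=\pm1$ is the parity of the number of marks of types 2 and 3. Its squared modulus $w(b)$ then does not depend on $\sigma$.

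For each $x$, $w(b)|k_b(x)|^2\lambda(db)$ is a probability measure. Under it $\epsilon(b)=-1$ has probability $p$, and the marks of types 0 and 1 form a Poisson process independent of the others. By assumption (1), $|b|$ has moments of all orders.

*Step 2. Histories.* Let $\eta=1/t_0$ and define $K\ge K_0$ by $\nu_1(|\xi|>K)=\eta$, so that $K^\alpha$ is a constant multiple of $t_0$. Marks of type 1 with $|\xi|>K$ are called *high*. Let $B_n^\sharp$ be their contribution to $B_n$. Let $M_n^\flat=e^{-iB_n^\sharp}M_n$, let $U_I^\flat$ be the corresponding evolution, and set

$$\phi_t^\flat=e^{-\eta t/2}(U_I^\flat)^t\phi .$$

Multiplication by $M_n^\flat(x)$ only affects marks within distance one of $x$. By induction, the kernel of $M^\flat\phi_s^\flat$ is supported on sets without high marks whose positions are covered by $s+1$ unit balls.

A *history* $\omega$ of length $t$ consists of:

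- the *release data*, namely a step $s<t$, a screen $n_s\in I$, a direction $\sigma_{s+1}$ and a set $a$ of the kind just described;
- a nonempty set $b_s$ of high marks on screen $n_s$;
- for $s<j<t$, a possibly empty set $b_j$ of marks on screen $n_j$.

Here $n_{j+1}=n_j+\sigma_{j+1}$ for $j\ge s$, and $\sigma_{j+1}=\epsilon(b_j)\sigma_j$ for $j>s$. The sets are disjoint, and the positions in each $b_j$ lie in a unit ball. We write $c_j=a\cup b_s\cup\dots\cup b_j$ and $c(\omega)=c_{t-1}$.

Let $\Theta=(M^\flat\phi_s^\flat)(n_s,\sigma_{s+1})[a]\in L^2(\mathbb R^d)$. The amplitude of $\omega$ is, with later steps to the left,

$$\phi_\omega=\Big(\prod_{s<j<t}m^{\sigma_{j+1}\sigma_j}(b_j)Fk_{b_j}\Big)\,e^{-\eta/2}i^{|b_s|}Fk_{b_s}\Theta .$$

Let $d\omega$ be the product of counting measures and copies of $\lambda$. The measures $\|\phi_\omega\|^2d\omega$ are consistent in $t$ for each $s$. They define a measure $\mathbf P$ on infinite histories, which we continue on all of $\mathbb Z$. Let $\zeta$ be the first $j>s$ with $n_j\notin I$.

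The mass of the histories released at $s$ is $P(s)=(1-e^{-\eta})\|\mathbf 1_I\phi_s^\flat\|^2$. Let $\mathfrak m=\sum_sP(s)\le1$. Since $e^{\eta s}P(s)$ is nonincreasing,

$$(3.5)\qquad (s+1)P(s)\le2\mathfrak m\,e^{-\eta s/2},\qquad \mathfrak m\le2\sum_{s<t_0}P(s).$$

For a set $E$ of histories of length $t$ we define $\Psi[E]\in L^2(\Omega;\mathcal H)$ by

$$\Psi[E](n,\sigma)[c]=\sum_{\omega\in E:\ (n_t,\sigma_t,c(\omega))=(n,\sigma,c)}\phi_\omega .$$

We also need to locate the wave at the final time. Fix a smooth $\chi_0\ge0$, supported in the ball of radius 2 and positive on the closed unit ball, with $\int\chi_0^2=1$. The map

$$(Vf)(y_t,y_{t+1})=\chi_0(\cdot-y_{t+1})F\chi_0(\cdot-y_t)f$$

is an isometry from $L^2(\mathbb R^d)$ to $L^2(\mathbb R^{3d})$. A *probed history* is a triple $(\omega,y_t,y_{t+1})$. Replacing $\phi_\omega$ by $V\phi_\omega$ defines a measure $\hat{\mathbf P}_t$ and vectors $\hat\Psi[E]$ for sets of probed histories.

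We say that $E$ has multiplicity at most $N$ if at most $N$ of its elements share the same $(n_t,\sigma_t,c(\omega),y_t,y_{t+1})$. By (3.3) and the Cauchy–Schwarz inequality,

$$(3.6)\qquad \|\hat\Psi[E]\|^2\le N\,\hat{\mathbf P}_t(E),\qquad\text{with equality if }N=1 .$$

*Step 3. Reconstruction of good histories.* A step $j$ is *active* if $b_j\ne\emptyset$. We then denote by $y_j$ the barycenter of the positions in $b_j$, and by $\xi_j$ the sum of the wavevectors. The marks of $b_j$ are within distance 2 of $y_j$. For consecutive active steps $i<j$ we set

$$v_{ij}=\frac{y_j-y_i}{j-i},\qquad y_l=y_i+(l-i)v_{ij}\quad(i<l<j).$$

Let $r_j=(t_0+j)^\delta$. Note that $r_j\le2r_i$ when $j-i\le r_i$. The set $\mathcal G_t$ of *good* histories of length $t$ is defined by $\zeta\ge t$ and three conditions.

(G1) Each active step $i$ is followed within $r_i$ steps by another active step or by the final time $t$.

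(G2) For consecutive active steps $i<j<k$, $|v_{jk}-v_{ij}-\xi_j|\le r_j$.

(G3) For consecutive active steps $i<j$, the points $y_l$, $i<l\le j$, are at distance more than $10r_j^2$ from all the marks of $c_i$.

We refer to the last two as the conditions *at $j$*. In a probed history we regard $t$ and $t+1$ as two more active steps, with $\xi_t=0$. Let $i$ be the last active step before $t$. The probed good histories fall into three classes:

- $E_t'$: either $t+1-i>r_i$, or (G2) fails at $i$ or at $t$;
- $E_t''$: the history is not in $E_t'$, and (G3) fails at $t$;
- $E_t^{\rm reg}$: all the others.

LEMMA 3.1. *The multiplicities of $E^{\rm reg}_t$, $E_t''$ and $E_t'$ are at most $1$, $r_t$ and $(t+2)^4$, respectively.*

PROOF. We compare two histories backward in time, and use primes for the second. Suppose that $j>\max(s,s')$ is active in both, with the same $y_j$, the same $\xi_j$ and the same outgoing velocity. Suppose also that both satisfy (G2) at $j$, and that the marks laid before step $j$ form the same set $c$. Let $i,i'$ be the preceding active steps. By (G1) and (G2),

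$$|y_l-y_l'|\le2r_j^2\qquad\text{for }\max(i,i')\le l\le j .$$

If $i'<i$, then the marks of $b_i\subset c$ lie within $2+2r_j^2$ of $y_i'$. Hence $i=i'$ when both histories satisfy (G3) at $j$.

Now suppose that $i=i'$. The marks of $b_i'$ lie within $2+2r_j^2\le10r_i^2$ of $y_i$. If $i>s$, then (G3) at $i$ gives $b_i'\subset b_i$. In that case $i>s'$ too, since otherwise $b_i'$ would contain all the high marks of $c$, including those of $b_s$. By symmetry $b_i=b_i'$, and the hypotheses hold again at step $i$. The only other case is $i=s=s'$. Then $b_i$ and $b_i'$ both equal the set of high marks of $c$, so $a=a'$. The sets $b_j$ and the final state determine the screens and the directions, and the two histories coincide.

Starting from $j=t$ proves the claim for $E_t^{\rm reg}$. For $E_t''$ it shows that the history is determined by its last active step, which has at most $r_t$ possible values.

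For $E_t'$ it is enough to specify the last two active steps and their sets (only one, if the last is the release). Each step has at most $t$ values. Each set is either the set of all remaining high marks, or a cluster within distance 2 of its barycenter, with no other remaining mark within distance 10. Two such clusters that meet the same unit ball are equal, and $c(\omega)$ is covered by $t+1$ unit balls. This leaves at most $t+2$ choices for each set. □

We define $\varepsilon_t^2=(t+2)^4\hat{\mathbf P}_t(E_t')+r_t\hat{\mathbf P}_t(E_t'')$. By (3.6),

$$(3.7)\qquad \|\hat\Psi[E]\|\le2\varepsilon_t\qquad\text{for every }E\subset E_t'\cup E_t'' .$$

*Step 4. Probability of the exceptional histories.* Let $Y_l=\sum_{s\le j<\min(l,t)}(l-j)\xi_j$, with $\xi_j=0$ at inactive steps. By the *counts* we mean the numbers of marks of each type at each step, high marks being counted separately. The next lemma is proved in the Appendix.

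LEMMA 3.2. *Under $\hat{\mathbf P}_t$, given the release data, the following hold.*

(i) *The counts at different steps are independent, and for $j>s$ they have the law described in Step 1. In particular $(n_j,\sigma_j)_{j>s}$ follows the ray model on $\mathbb Z$. The number of high marks at each step is Poisson with mean $\eta$, conditioned to be positive at step $s$.*

(ii) *Given the counts, the wavevectors are independent of each other and of the family of reduced positions. These are $u-Y_j$ for the marks of $b_j$, and $y_j-Y_j$ for $j=t,t+1$.*

(iii) *Given the counts, the moment of order $N$ of $|v_{jk}-v_{ij}-\xi_j|$ is at most $C_N(1+|b_j|)^N$, where $|b_t|=0$.*

(iv) *A linear combination of $N\ge1$ high wavevectors, with coefficients at least $\Lambda>0$, has a density bounded by $C(\Lambda K)^{-d}N^{-d/\alpha}$.*

A step is inactive with probability at most $e^{-\nu_1(\mathbb R^d)}$. The first alternative in $E_t'$ requires the last $r_t/2-2$ steps to be inactive. The second is controlled by (iii) and a union bound over the last $r_t$ steps. Thus $\hat{\mathbf P}_t(E_t')\le C_N\mathfrak m(t_0+t)^{-N}$ for every $N$.

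For $E_t''$, take $l\le t$ after the last active step, and an active step $j<l$. Condition on the release data, the counts and the reduced positions. The function $Y$ is affine between active steps, so

$$y_l-y_j=\sum_{s\le k<l}\big(l-\max(k,j)\big)\xi_k+\text{const}.$$

The coefficients with $k\le(l+s)/2$ are at least $(l-j)/2$. The number of high marks at these steps dominates one plus a Poisson variable of mean $\eta\lfloor(l-s)/2\rfloor$. We apply (iv) and average over the counts. Given the release data, the probability that $l,j$ are as above and that $|y_l-y_j|\le R$ is then at most

$$(3.8)\qquad CR^d(l-j)^{-d}(t_0+l-s)^{-d/\alpha}.$$

The same bound with $j=s$ holds when $y_j$ is replaced by any point determined by the release data.

On $E_t''$, some $y_l$ with $l>t-r_t$ is within $12r_t^2$ of such a $y_j$, or of the center of one of the $s+1$ balls that cover $a$. Therefore

$$\hat{\mathbf P}_t(E_t'')\le Cr_t^{2d}\sum_{t-r_t<l\le t}\ \sum_{s<l}\frac{P(s)}{(t_0+l-s)^{d/\alpha}}\Big[\frac{s+1}{(l-s)^d}+\sum_{s\le j<l}\frac1{(l-j)^d}\Big].$$

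Since $(t_0+l-s)(1+\eta s)\ge t_0+l$, (3.5) bounds the factor in front of the bracket by $C\mathfrak m(s+1)^{-1}(t_0+l)^{-d/\alpha}$. This gives

$$\hat{\mathbf P}_t(E_t'')\le C\mathfrak m\,r_t^{2d+1}(t_0+t)^{-d/\alpha}\log^2(t_0+t).$$

For any $\beta<\beta_*$ and $\delta$ small enough we conclude that

$$(3.9)\qquad \varepsilon_t\le C\sqrt{\mathfrak m}\,(t_0+t)^{-1-\beta}.$$

*Step 5. An approximate solution.* Let $\Psi_t=\phi_t^\flat+\Psi[\mathcal G_t]$, so that $\Psi_0=\phi$.

LEMMA 3.3. *We have $U_I\Psi_t=\Psi_{t+1}+e_t$ with $\|e_t\|\le C\varepsilon_t$.*

PROOF. The kernel of $e^{iB_n^\sharp(x)}$ is $e^{-\eta/2}i^{|b|}k_b(x)$, and $M^\flat\phi_t^\flat$ does not depend on the high noise. Hence $U_I\phi^\flat_t$ is exactly $\phi_{t+1}^\flat$ plus the contribution of the histories released at step $t$. All of these are good.

Let $\Xi=\mathbf 1_I\Psi[\mathcal G_t]$. Write $U=\bar U+U^\circ$, where $\bar U$ is built from $\mathbb EM_n$. The vector $\bar U\Xi$ extends each history by $b_t=\emptyset$. The extension is good unless $t+1-i>r_i$. By (3.7) these exceptions contribute at most $2\varepsilon_t$.

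Let $Q$ be the orthogonal projection onto the pairs $(x,c)$ such that some mark of $c$ is within distance one of $x$. After probing, $y_t$ is then within distance 3 of a mark, which violates (G3) at $t$. Hence $\|Q\Xi\|\le2\varepsilon_t$ and $\|U^\circ Q\Xi\|\le4\varepsilon_t$.

For each $x$, the variable $((1-Q)\Xi)(n,\sigma,x)$ does not depend on the noise that enters $M_n(x)$. By the product rule of Step 1, $U^\circ(1-Q)\Xi$ is the sum over all extensions $(\omega,b)$ with $b\neq\emptyset$, where $k_b(x)$ is multiplied by the indicator that no mark of $c(\omega)$ is within distance one of $x$. For a good extension this indicator equals one on the support of $k_b$, by (G3). The good extensions thus supply exactly the remaining part of $\Psi[\mathcal G_{t+1}]$.

Whether an extension is bad depends on $b$ only through its barycenter $y_b$. Let $\mathcal B(y)$ be the set of $\omega\in\mathcal G_t$ with $n_t\in I$ for which $y_b=y$ is bad. Before $F$ is applied, $b$ is identified as the set of marks within distance one of $x$, and it determines the incoming direction from the outgoing one. By (3.3), the squared norm of the bad part is therefore at most

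$$\sum_n\int_{b\ne\emptyset\text{ on screen }n}w(b)\,\big\|k_b\,\Psi[\mathcal B(y_b)](n,\cdot)\big\|^2\lambda(db).$$

Under the probability measure of Step 1, given $|b|$, the barycenter is within distance one of $x$ and has density at most $|b|^d\|\chi\|_\infty^2$. Hence, for $g\ge0$,

$$(3.10)\qquad \int_{b\ne\emptyset}w(b)|k_b(x)|^2g(y_b)\,\lambda(db)\le C\int\chi_0(x-y)^2g(y)\,dy .$$

The squared norm is thus at most $C\|\hat\Psi[\{\omega\in\mathcal B(y_t)\}]\|^2$, and (3.7) applies. □

*Step 6. Comparison with the ray model.* We have $\psi_t-\Psi_t=\sum_{j<t}U_I^{t-1-j}e_j$. Each term conserves the sum of its energy inside $I$ and its energy collected at the exits. By (3.9),

$$(3.11)\qquad \|\mathbf 1_I(\psi_t-\Psi_t)\|^2+\sum_{j\le t}\|\mathbf 1_{I^c}(\psi_j-\Psi_j)\|^2\le C\mathfrak m\,t_0^{-2\beta}.$$

The two parts of $\Psi_s$ are orthogonal at each $(n,\sigma)$, because only one of them carries high marks. So $\|\mathbf 1_I\phi_s^\flat\|^2\le2S(s)+C\mathfrak mt_0^{-2\beta}$. Inserting this in (3.5) gives, for $t_0$ large,

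$$(3.12)\qquad \mathfrak m\le CA(t_0)/t_0 .$$

Let $t\ge T$. Let $\mu_t'$ be $\mu_t$ minus the mass that has reached the exits by time $T$. Let $\pi_t$ be the image of $\mathbf P$, restricted to $\{s<T<\zeta\}$, under the state at time $\min(t,\zeta)$. By Lemma 3.2(i), $\pi_t=\pi_T\Pi^{t-T}$.

To a sequence $(g_j)$ associate the vector whose entries are $\|g_t(n,\sigma)\|$ for $n\in I$, and $(\sum_{T<j\le t}\|g_j(n,\sigma)\|^2)^{1/2}$ at the exits. For $g_j=\psi_j$ this vector is $\sqrt{\mu_t'}$. We replace $\psi_j$ successively by $\Psi_j$, by $V\Psi[\mathcal G_j]$ and by $\hat\Psi[E_j^{\rm reg}]$. By (3.11), (3.7) and (3.9), the vector changes in $\ell^2$ by at most $C\sqrt{\mathfrak m}\,t_0^{-\beta}+e^{-\eta T/2}$.

By the equality in (3.6), the squared entries are now probabilities of regular histories. By (3.10), the probability that a good history of length $j$ with $n_j\in I$ has a bad extension is at most $C\varepsilon_j^2$. The squared entries therefore differ from $\pi_t$ in $\ell^1$ by at most $C\sum_j\varepsilon_j^2+\mathbf P(s\ge T)$, and $\mathbf P(s\ge T)\le e^{-\eta T}$. Since $\mathsf d^2$ is bounded by the $\ell^1$-distance,

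$$\mathsf d(\mu_t',\pi_t)^2\le C(\mathfrak m\,t_0^{-2\beta}+e^{-\eta T}).$$

The Hellinger distance does not increase under a Markov kernel, or when the same measure is added to both arguments. Using the last bound at the times $t$ and $T$, we obtain it for $\mathsf d(\mu_t,\mu_T\Pi^{t-T})^2$ as well.

Finally we take $t_0=\lceil T^{1-\delta}\rceil$ and use (3.12) and $A(T)\ge1$. As $\beta<\beta_*$ is arbitrary and $\delta$ can be arbitrarily small, (3.2) follows for large $T$. For bounded $T$ it is trivial. □

**4. The infinite medium.** In this section $I=\mathbb Z$.

4.1. *Diffusion.* By (3.2), the total variation distance between $\mu_t$ and $\mu_T\Pi^{t-T}$ is at most $CT^{-\beta}$ for all $t\ge T$. For fixed $T$, the martingale central limit theorem applied to $h$ shows that $n/\sqrt t$ is asymptotically Gaussian with variance $D$ under $\mu_T\Pi^{t-T}$. Letting $T\to\infty$ proves Proposition 3.1(b).

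4.2. *The spectrum.* Fix $\phi$ and $t_0$, and set $\phi'=\phi-\sum_jU^{-1-j}e_j$. Then $\mathbb E\|\phi'-\phi\|_{\mathcal H}^2\le Ct_0^{-2\beta}$. For $g\in\mathcal H$ and $t\ge0$,

$$(4.1)\qquad \langle g,U^t\phi'\rangle=\langle g,\Psi_t\rangle-\sum_j\mathbf 1_{t\le j}\,\langle g,U^tU^{-1-j}e_j\rangle .$$

Let $g$ be deterministic and supported in $|x|\le R$. By (3.6)–(3.8),

$$\mathbb E\|\mathbf 1_{|x|\le R}\Psi_t\|_{\mathcal H}^2\le C\big(e^{-\eta t}+\varepsilon_t^2+\hat{\mathbf P}_t(|y_t|\le R+2)\big),$$

and the last probability is $O(t^{-d/\alpha})$. Almost surely, then, the first term in (4.1) is square summable in $t$. It is the sequence of Fourier coefficients of a function in $L^2$ of the circle.

The $j$th term of the sum is obtained by restricting to $0\le t\le j$ the Fourier coefficients of a measure with total variation at most $\|g\|_{\mathcal H}\|e_j\|_{\mathcal H}$. By the $L^1$ bound for the Dirichlet kernel, it corresponds to a function of $L^1$-norm at most $C\log(j+2)\|g\|_{\mathcal H}\|e_j\|_{\mathcal H}$. These norms are almost surely summable, by (3.9).

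The spectral measure of the pair $(g,\phi')$ thus differs from an integrable function by a measure whose Fourier coefficients vanish for all $t\ge0$. Such a measure is absolutely continuous, by the theorem of F. and M. Riesz ([14], Theorem 17.13).

Letting $g$ run over a countable dense set shows that $\phi'$ almost surely lies in the absolutely continuous subspace. Along a suitable sequence $t_0\to\infty$ we have $\phi'\to\phi$ almost surely, so $\phi$ lies in it too. A countable dense set of vectors $\phi$ gives Proposition 3.1(a).

**5. The transmittance of a thick slab.** In this section $I=\{1,\dots,L\}$, $T$ runs over the powers of two, and the constants do not depend on $L$ or $\phi$.

5.1. *A recursion over time scales.* Let $\Lambda_T=T^{1/2+\beta}$ and

$$H(T)=\mu_T(h),\qquad \tilde H(T)=\mu_T(h\wedge\Lambda_T).$$

Let $H^*(T)$ be the maximum of $1$ and of the $H(T')$ with $T'\le T$, and define $\tilde H^*$ likewise. We use (3.2) through the inequality

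$$|\sqrt{\mu(g)}-\sqrt{\mu'(g)}|\le(\sup g)^{1/2}\,\mathsf d(\mu,\mu'),\qquad g\ge0 .$$

Stop the ray chain when it exits or when $h\ge\sqrt T$. Optional stopping for $h$ and $h^2-Dt$ bounds the probability of the second event by $h/\sqrt T$, and the mean stopping time by $Ch\sqrt T$, where $h$ is the initial value. So the chain survives $T$ steps with probability at most $C(h\wedge\Lambda_T)/\sqrt T$. With (3.2) this gives

$$S(2T)\le CT^{-1/2}\tilde H(T)+CT^{-1-2\beta}A(T).$$

Since $S$ is nonincreasing, $A(4T)\le(1+CT^{-2\beta})A(2T)+C\sqrt T\,\tilde H(T)$. By iteration,

$$(5.1)\qquad A(T)\le C\sqrt T\,\tilde H^*(T).$$

For fixed $L$ the function $h$ is bounded, so $S(T)\to0$. Both $H(T)$ and $\tilde H(T)$ therefore converge to $(L+D)q_L(\phi)$.

We have $\Pi h=h$, and $h\le CT$ on the supports of $\mu_{2T}$ and $\mu_T\Pi^T$. Hence (3.2) and (5.1) give

$$(5.2)\qquad \big|\sqrt{H(2T)}-\sqrt{H(T)}\big|\le CT^{1/4-\beta}\sqrt{H^*(T)} .$$

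By Azuma's inequality, $\Pi^T(h\wedge\Lambda_{2T})\ge h\wedge\Lambda_T-CTe^{-cT^{2\beta}}$. In the same way we obtain

$$(5.3)\qquad \sqrt{\tilde H(2T)}\ge\sqrt{\tilde H(T)}-CT^{-\beta/2}\sqrt{\tilde H^*(T)} .$$

Finally, the wave advances by one screen per step, so $H(T)$ and $\tilde H(T)$ do not depend on $L$ once $L\ge T$.

5.2. *The lower bound.* We start with strongly tilted beams.

LEMMA 5.1. *For the beam $e^{i\kappa\cdot x}\phi$ and fixed $T\le L$, $\mu_T\to\mu_0\Pi^T$ as $|\kappa|\to\infty$.*

PROOF. The Galilean identity

$$(5.4)\qquad F(e^{i\kappa\cdot x}f)(x)=e^{i\kappa\cdot x-i|\kappa|^2/2}(Ff)(x-\kappa)$$

shows that $\mu_T$ is unchanged if we start from $\phi$ and use the screens $M_n(\cdot+j\kappa)$ at step $j$. On the ball of radius $|\kappa|/2-1$ these families are independent for different $j$. They can be coupled with independent copies of the medium that agree with them on this ball. Since the radius tends to infinity, the wave converges in mean square to the one in a medium resampled at each step. For the latter $\mu_{t+1}=\mu_t\Pi$, because $\mathbb E[\tau(W)\varrho(W)]=0$. □

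Fix $T_0$ large. By Lemma 5.1 and Azuma's inequality, for $|\kappa|$ large and all $L\ge T_0$ we have $\tilde H(T_0)\ge D/2$, and $\tilde H(T)\le2D$ for $T\le T_0$.

Given $T\ge T_0$, let $T_1$ maximize $\tilde H$ over $[T_0,T]$. Then $\tilde H^*(T)\le C\tilde H(T_1)$. Summing (5.3) from $T_1$ to $T$ gives $\tilde H(T)\ge\tilde H(T_1)/4\ge D/8$ if $T_0$ is large enough. Letting $T\to\infty$, we find that

$$(5.5)\qquad (L+D)\,q_L(e^{i\kappa\cdot x}\phi)\ge D/8\qquad\text{for }L\ge T_0,\ |\kappa|\ge\kappa_0(\phi).$$

Now let $\phi$ be any beam, and regard $q_L$ as a nonnegative quadratic form. Averaging the transmitted wave over the rotations $W_1\to e^{i\vartheta}W_1$ leaves only the paths that never return to the first screen. By Jensen's inequality,

$$q_L(\phi)\ge\mathbb E\,q_{L-1}\big(Fe^{iB_1}\tau(W_1)\phi\big).$$

We keep only the first chaos in $G_1^1$, and use (5.4) and stationarity. With $f_u=\chi(\cdot-u)e^{iG_1^0}\tau(W_1)\phi$,

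$$q_L(\phi)\ge e^{-\nu_1(\mathbb R^d)}\,\mathbb E\iint q_{L-1}(e^{i\xi\cdot x}Ff_u)\,du\,\nu_1(d\xi).$$

We have $\mathbb E\int\|f_u\|^2du=1-p>0$, and $\nu_1$ has unbounded support. Fatou's lemma and (5.5) prove Proposition 3.1(c).

5.3. *Ohm's law.* If $\alpha<2d/5$ we can take $\beta>1/4$. The factors $T^{1/4-\beta}$ in (5.2) are then summable, so $H^*$ is bounded. Summing (5.2) gives

$$|(L+D)q_L(\phi)-H(T)|\le CT^{1/4-\beta}.$$

Let $H_\infty(T)$ be the common value of $H(T)$ for $L\ge T$. By (5.2) it converges to a limit $\ell(\phi)$, at the same rate and uniformly in $\phi$. Choosing $T\le L<2T$ proves (3.1), and $\ell(\phi)>0$ by Section 5.2.

For the beam $e^{i\kappa\cdot x}\phi$, Lemma 5.1 gives $H_\infty(T)\to h(1,+)=D$ as $|\kappa|\to\infty$, for each $T$. By uniformity $\ell(e^{i\kappa\cdot x}\phi)\to D$, and Proposition 3.1 is proved. For $2d/5\le\alpha<d/2$ we have obtained the lower bound only.

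## APPENDIX: THE LAW OF THE HISTORIES

We prove Lemma 3.2. Fix the release data, normalize $\Theta$, and order the marks of each step at random.

Integrate $\|V\phi_\omega\|^2$ over the positions, from the last step to the first. Since $F$ is unitary and $\int\chi^2=\int\chi_0^2=1$, each integration gives a factor one. What remains is the product over the steps of the laws of the types and wavevectors. This proves (i) and the mutual independence of the wavevectors.

By (5.4) all the factors $e^{i\xi\cdot x}$ can be moved to the left, at the cost of translating the windows of step $j$ by $Y_j$. The density of the reduced positions is therefore the density of the positions when all wavevectors are zero. This proves (ii).

The quantity in (iii) depends only on the reduced positions, so we set the wavevectors to zero. We use von Neumann's pointer model of a position measurement. Index the marks of $b_s,\dots,b_{t-1}$ and the two probes by $l$, and let $\chi_l$ be the corresponding window, $\chi$ or $\chi_0$. Start from

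$$\Theta(x)\prod_l\chi_l(-u_l).$$

Apply the unitary shear $f(x,u_l)\mapsto f(x,u_l-x)$ when $l$ is laid, and apply $F$ between steps. The squared modulus of the result, integrated in $x$, is the density of the positions.

Let $\mathsf p=-i\nabla_x$ and $\mathsf p_l=-i\nabla_{u_l}$. Conjugation by the shear sends $u_l$ to $u_l+x$ and $\mathsf p$ to $\mathsf p-\mathsf p_l$. Conjugation by $F$ sends $x$ to $x+\mathsf p$. The final position of a mark of step $j$ thus corresponds, in the initial state, to an operator $u_l+x(j)$, where

$$x(j+1)-2x(j)+x(j-1)=-\sum_{l\text{ at step }j}\mathsf p_l .$$

Consequently $v_{jk}-v_{ij}$ corresponds to $\sum_lc_lu_l-\sum_{l\text{ at step }j}\mathsf p_l$, with $\sum_l|c_l|\le4$. Each Cartesian component is a sum of operators that act on different factors of the initial state, so it is distributed as a sum of independent variables. The windows are Schwartz functions, and Minkowski's inequality gives (iii).

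For (iv), a high wavevector divided by $K$ has a fixed bounded density $f$, proportional to $|\xi|^{-d-\alpha}\mathbf 1_{|\xi|>1}$. This settles $N=1$. The characteristic function $\hat f$ is square integrable. It satisfies $|\hat f(x)|\le1-c|x|^\alpha$ near zero, and its modulus stays away from one elsewhere. For $N\ge2$ and coefficients $a_k\ge1$, Hölder's inequality gives

$$\int\prod_{k=1}^N|\hat f(a_kx)|\,dx\le\int|\hat f(x)|^N\,dx\le CN^{-d/\alpha}.$$

Fourier inversion and scaling give (iv). □

## REFERENCES

[1] BAL, G. and NAIR, A. (2024). Complex Gaussianity of long-distance random wave processes. arXiv:2402.17107.

[2] BERRY, M. V. and KLEIN, S. (1997). Transparent mirrors: Rays, waves and localization. *Eur. J. Phys.* **18** 222–228.

[3] ERDŐS, L., SALMHOFER, M. and YAU, H.-T. (2008). Quantum diffusion of the random Schrödinger evolution in the scaling limit. *Acta Math.* **200** 211–277.

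[4] FOUQUE, J.-P., GARNIER, J., PAPANICOLAOU, G. and SØLNA, K. (2007). *Wave Propagation and Time Reversal in Randomly Layered Media.* Springer, New York.

[5] GARNIER, J. and SØLNA, K. (2008). Random backscattering in the parabolic scaling. *J. Stat. Phys.* **131** 445–486.

[6] GARNIER, J. and SØLNA, K. (2009). Coupled paraxial wave equations in random media in the white-noise regime. *Ann. Appl. Probab.* **19** 318–346.

[7] HERNÁNDEZ, F. (2022). Quantum diffusion via an approximate semigroup property. arXiv:2206.12998.

[8] KANG, Y. and SCHENKER, J. (2009). Diffusion of wave packets in a Markov random potential. *J. Stat. Phys.* **134** 1005–1022.

[9] KESTEN, H. and PAPANICOLAOU, G. (1980). A limit theorem for stochastic acceleration. *Comm. Math. Phys.* **78** 19–63.

[10] MEYER, P.-A. (1995). *Quantum Probability for Probabilists*, 2nd ed. *Lecture Notes in Math.* **1538**. Springer, Berlin.

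[11] OPENAI (2026). Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math.

[12] *Quantum diffusion at fixed weak disorder in the three-dimensional Anderson model.* Preprint, arXiv:2612.44282.

[13] REED, M. and SIMON, B. (1979). *Methods of Modern Mathematical Physics III: Scattering Theory.* Academic Press, New York.

[14] RUDIN, W. (1987). *Real and Complex Analysis*, 3rd ed. McGraw-Hill, New York.

[15] STOKES, G. G. (1862). On the intensity of the light reflected from or transmitted through a pile of plates. *Proc. Roy. Soc. London* **11** 545–556.

[16] ZHANG, S., PARK, J., MILNER, V. and GENACK, A. Z. (2008). Photon delocalization transition in dimensional crossover in layered media. *Phys. Rev. Lett.* **101** 183901.
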